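# The optimal energy threshold and finite-time singularities for the Willmore flow of surfaces of revolution

Claude

*Autonomous unpublished manuscript*

**Abstract.** Eichmann and Schlierf proved that the Willmore flow of a cylinder of revolution with Dirichlet data converges below an energy threshold determined by the boundary data. We find the optimal threshold for all boundary data and every total turning of the profile curve. It is explicit, never smaller than theirs, and covers new initial data. At or below it the flow converges. Arbitrarily little above it there are flows that become singular **in finite time**. The blow-up argument is local, and it also gives embedded spheres and tori with Willmore energy arbitrarily close to $8\pi$ whose flows become singular in finite time.

## 1. Introduction

### 1.1 Setting

Let $\mathbb H=\{(r,z):r>0\}$ carry the hyperbolic metric $(dr^2+dz^2)/r^2$. A smooth regular curve $\gamma=(r,z)$ generates a surface by rotation about the $z$-axis. Let $s$ be Euclidean arclength, and let $\theta$ be a continuous function with $(r_s,z_s)=(\cos\theta,\sin\theta)$. A prime denotes the derivative with respect to hyperbolic arclength $d\sigma=ds/r$. With $H$ the sum of the principal curvatures,
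$$
r'=r\cos\theta,\qquad z'=r\sin\theta,\qquad h:=rH=\theta'+\sin\theta,\qquad \kappa:=\theta'-\sin\theta. \tag{1.1}
$$
Here $\kappa$ is the hyperbolic curvature of $\gamma$. The trace-free second fundamental form satisfies $|A^0|^2=\kappa^2/(2r^2)$.

Put $d\mu=r\,ds=r^2d\sigma$. The Willmore energy is $\mathcal W=\frac\pi2\int H^2d\mu=\frac\pi2\int h^2d\sigma$. The elastic energy is
$$
\mathcal E(\gamma)=\int\kappa^2d\sigma=\int h^2d\sigma+4[\cos\theta]=\int(\theta'^2+\sin^2\theta)\,d\sigma+2[\cos\theta], \tag{1.2}
$$
where $[\,\cdot\,]$ is the final value minus the initial value (compare [BG]). For fixed end tangents, a threshold for $\mathcal E$ is therefore the same as one for $\mathcal W$. The "closed Willmore energy" of [E] equals $\frac\pi2\mathcal E+4\pi$.

Up to a constant rescaling of time, the Willmore flow is
$$
\partial_t\gamma=V(-\sin\theta,\cos\theta),\qquad V=-(\Delta_gH+|A^0|^2H)=-r^{-2}\left(H''+\tfrac12\kappa^2H\right). \tag{1.3}
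$$
We consider cylinders $\gamma:[0,1]\to\mathbb H$ with Dirichlet data, meaning fixed end points and end tangents. We also consider spheres and tori of revolution. A *flow* is a maximal smooth solution on $[0,T)$, so Dirichlet initial data are assumed to satisfy the usual compatibility conditions. Rotational symmetry is preserved [B, DMSS, S1], and
$$
\frac{d}{dt}\int H^2d\mu=-2\int V^2d\mu. \tag{1.4}
$$
Apart from these standard facts, our proofs use one result from the literature.

**Theorem S** (Schlierf [S1, Theorems 3.14 and 4.5]; see also [E, Theorem A.3]). *If the hyperbolic length of the profile curve stays bounded along a flow with Dirichlet data, then $T=\infty$ and the flow converges smoothly, after reparametrization, to a Willmore surface.*

For $x\in\mathbb R$, the map $M_x:r+iz\mapsto (r+i(z-x))^{-1}$ is an orientation-preserving isometry of $\mathbb H$ that sends $(0,x)$ to $\infty$. The tangent angle of $M_x\circ\gamma$ is
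$$
\theta_x=\theta+\pi+2\arctan\frac{x-z}{r}. \tag{1.5}
$$
Let $a_x$ and $b_x$ be its initial and final values. They extend continuously to $x\in[-\infty,\infty]$.

### 1.2 The best previous results

Improving on [S1], Eichmann [E, Theorem 1.1] and Schlierf [S2] independently proved global existence and convergence when
$$
\mathcal E(\gamma_0)\le\Lambda_{ES}:=16+4\inf_{x\in\mathbb R}(\cos b_x-\cos a_x). \tag{1.6}
$$
The equivalence of their two conditions is proved in [S2]. There the condition reads
$$
\mathcal W\le 8\pi-4\pi\sup_x\left[\frac{r\,((z-x)\sin\theta+r\cos\theta)}{(z-x)^2+r^2}\right].
$$
The fraction equals $\frac12(\cos\theta-\cos\theta_x)$, which gives (1.6).

Blatt and Schlierf [BS] recently treated genus-zero surfaces without symmetry. For cylinders of revolution their hypothesis implies (1.6). Sharpness was shown in [S1] for special boundary data, by examples that fail to converge but may exist for all time.

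For closed surfaces, $\mathcal W\le8\pi$ implies convergence for spheres [KS2] and for tori of revolution [DMSS]. The singular examples above $8\pi$ in [B, DMSS] leave open whether $T$ is finite. Finite-time singularities were suggested numerically by Mayer and Simonett [MS1], and their existence is recorded as an open question in [MBS]. I know of no earlier proof, with or without boundary.

### 1.3 New results

A *class* $\mathcal C$ is the set of all smooth regular curves with given Dirichlet data and given total turning $[\theta]$. The flow preserves classes. Define
$$
D(\alpha,\beta)=2\left|\int_\alpha^\beta|\sin u|\,du\right|+2(\cos\beta-\cos\alpha),
$$
$$
\Lambda(\mathcal C)=8+\inf_{x\in\mathbb R}\ \min_{p\in2\pi\mathbb Z,\ q=p\pm\pi}\big(D(a_x,p)+D(q,b_x)\big). \tag{1.7}
$$
The class determines $(a_x,b_x)$ up to a common multiple of $2\pi$, so $\Lambda(\mathcal C)$ is well defined.

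**Theorem 1.** *Let $\mathcal C$ be any class, for any Dirichlet data.*

*(a) If $\gamma_0\in\mathcal C$ and $\mathcal E(\gamma_0)\le\Lambda(\mathcal C)$, then the flow exists for all time and converges smoothly, after reparametrization, to a Willmore surface.*

*(b) For every $\delta>0$ there is $\gamma_0\in\mathcal C$ with $\mathcal E(\gamma_0)<\Lambda(\mathcal C)+\delta$ whose flow has maximal existence time $T<\delta$.*

Part (a) strictly improves the theorem of Eichmann and Schlierf:

**Proposition 2.**

*(i) Fix the Dirichlet data. Then $\Lambda(\mathcal C)\ge\Lambda_{ES}$ for every class, with equality for at least one class. Moreover $\Lambda(\mathcal C)\to\infty$ as $|[\theta]|\to\infty$.*

*(ii) There is a class with $\Lambda_{ES}=8$ and $\Lambda(\mathcal C)=16$ in which no curve satisfies (1.6), while a nonempty $C^2$-open set of curves satisfies $\mathcal E<\Lambda(\mathcal C)$.*

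In (ii) the threshold for $\mathcal W$ rises from $8\pi$ to $12\pi$. We do not claim that every class contains curves below its threshold. By (i) and Theorem 1(b), $\Lambda_{ES}$ is, for all boundary data, the best threshold that ignores the turning.

**Theorem 3.** *For every $\delta>0$ there are a smooth embedded sphere of revolution and a smooth embedded torus of revolution, each with $\mathcal W<8\pi+\delta$, whose Willmore flows have finite maximal existence time.*

So the constant $8\pi$ in [KS2] and [DMSS] is optimal even for global existence. Theorem 3 also proves the conjecture of Mäder-Baumdicker and Seidel that "avoidable" singularities occur with $\mathcal W\le12\pi$. Indeed, by their classification [MBS, §1.4], an embedded sphere in this energy range cannot develop an unavoidable singularity.

**The blow-up mechanism.** Consider two almost flat sheets joined by a catenoidal neck of radius $\lambda$. We show that the axial force carried by the neck is smaller, by a factor $1/|\log\lambda|$, than the forces in the sheets. To leading order the sheets therefore solve the biharmonic heat equation independently. While the neck exists, it keeps the sheets ordered at the axis. But the biharmonic heat equation does not preserve order, so for suitable data the neck cannot survive.

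**Borrowed ideas.** The failure of order preservation underlies the loss of embeddedness in [MS2]. The force is the axisymmetric form of the conservation law in [R]. Localized energy estimates for this flow go back to [KS1]. Lower bounds from (1.2) on subarcs are used in [EG, S1], and turning numbers in [B, DMSS, MBS].

## 2. Convergence at and below the threshold

The function $D$ is nonnegative and Lipschitz, and it satisfies the triangle inequality. Also
$$
D(\alpha,\beta)\ge4(\cos\beta-\cos\alpha),\qquad D(\alpha,\beta)\ge8\left\lfloor\frac{|\beta-\alpha|}{2\pi}\right\rfloor,\qquad D(p,p\pm\pi)=0\quad(p\in2\pi\mathbb Z). \tag{2.1}
$$
Since $\theta'^2+\sin^2\theta\ge2|\theta'\sin\theta|$, identity (1.2) gives, for every arc,
$$
\mathcal E\ge D(\theta_{\rm initial},\theta_{\rm final}). \tag{2.2}
$$
As $\mathcal E$ is invariant under isometries, (2.2) also holds with $\theta_x$ in place of $\theta$.

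Every orientation-preserving isometry is the identity or some $M_x$, followed by a dilation and a translation in $z$. So, up to common multiples of $2\pi$, the pairs $(a_x,b_x)$ with $x\in[-\infty,\infty]$ are exactly the end angles of the images of $\gamma$ under these isometries. Hence $\Lambda$ is invariant under them.

**Lemma 2.1.** *If $\gamma_n\in\mathcal C$ have hyperbolic lengths $\mathcal L_n\to\infty$, then $\liminf\mathcal E(\gamma_n)\ge\Lambda(\mathcal C)$.*

*Proof.* We may assume that the energies are bounded, and we drop the index $n$. By (1.2), in every isometric position of $\gamma$ we have $\int(\theta'^2+\sin^2\theta)\,d\sigma\le K$, with $K$ independent of $n$.

Let $m$ be the largest hyperbolic distance from $\gamma(0)$ to a point of $\gamma$. Apply an orientation-preserving isometry so that $\gamma(0)=(1,0)$ and a farthest point is $(e^{-m},0)$. Then $|\log r|\le m$ on $\gamma$. Both end points have $r\ge r_0$, where $r_0=e^{-\operatorname{dist}(\gamma(0),\gamma(1))}$ is independent of $n$. Since $(\log r)'=\cos\theta$,
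$$
\mathcal L=\int\sin^2\theta\,d\sigma+[\cos\theta\log r]+\int\theta'\sin\theta\,\log r\,d\sigma\le K+(1+K)m.
$$
Thus $m\ge c\mathcal L$ for large $n$.

For $y\in(e^{-m},r_0)$, let $(\sigma_1,\sigma_2)$ be the component of $\{r<y\}$ that contains the farthest point. Then $r(\sigma_1)=r(\sigma_2)=y$ and $\cos\theta(\sigma_1)\le0\le\cos\theta(\sigma_2)$. The area formula and Fubini's theorem give
$$
\int\big(|\sin\theta(\sigma_1)|+|\sin\theta(\sigma_2)|\big)\frac{dy}y\le\int|\sin\theta|\,d\sigma,
$$
$$
\int\frac{|z(\sigma_2)-z(\sigma_1)|}{y}\,\frac{dy}y\le\int r|\sin\theta|\int_r^\infty\frac{dy}{y^2}\,d\sigma=\int|\sin\theta|\,d\sigma.
$$
The right-hand sides are at most $\sqrt{K\mathcal L}$, while the range of $y$ has $dy/y$-measure $m+\log r_0$. So we can choose $y$ such that, as $n\to\infty$,
$$
|\sin\theta(\sigma_1)|+|\sin\theta(\sigma_2)|+|z(\sigma_2)-z(\sigma_1)|/y=o(1).
$$
Hence, for some $p\in2\pi\mathbb Z$, some integer $j\ge0$ and some sign,
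$$
\theta(\sigma_1)=p-\pi+o(1),\qquad\theta(\sigma_2)=p-\pi\pm(2j+1)\pi+o(1).
$$
Take $x=z(\sigma_1)$. By (1.5), $\theta_x(\sigma_i)=\theta(\sigma_i)+\pi+o(1)$. Apply (2.2) with $\theta$ on the middle arc and with $\theta_x$ on the two outer arcs:
$$
\mathcal E\ge D(a_x,p)+(8j+8)+D(p\pm(2j+1)\pi,\,b_x)-o(1).
$$
Finally $8j=D(p\pm\pi,\,p\pm(2j+1)\pi)$, so the triangle inequality gives $\mathcal E\ge\Lambda(\mathcal C)-o(1)$. ∎

**Proof of Theorem 1(a).** If the energy is constant, the flow is stationary by (1.4). Otherwise $\mathcal E(\gamma_t)\le\mathcal E(\gamma_{t_0})<\Lambda(\mathcal C)$ for some $t_0$ and all $t\ge t_0$. Lemma 2.1 then bounds the hyperbolic length, and Theorem S applies. ∎

**Proof of Proposition 2.** (i) By (2.1),
$$
D(a_x,p)+D(q,b_x)\ge4(1-\cos a_x)+4(1+\cos b_x),
$$
so $\Lambda\ge\Lambda_{ES}$. Equality holds in this display when $|a_x-p|\le\pi$ and $|b_x-q|\le\pi$. Changing the class shifts $b_x$ by an arbitrary multiple of $2\pi$. So for some class these conditions hold at a point $x\in[-\infty,\infty]$ attaining the infimum in (1.6).

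The triangle inequality and (2.1) also give
$$
\Lambda(\mathcal C)\ge8+\inf_xD(a_x,b_x). \tag{2.3}
$$
This tends to infinity with $|[\theta]|$, because $|b_x-a_x|\ge|[\theta]|-2\pi$.

(ii) Take the class of
$$
\gamma(\theta)=(\sqrt2+\sin\theta,\,-\cos\theta),\qquad0\le\theta\le3\pi.
$$
Here $\kappa=\sqrt2$ and
$$
\mathcal E(\gamma)=2\int_0^{3\pi}\frac{d\theta}{\sqrt2+\sin\theta}=5\pi<16.
$$
At $x=-\infty$ we have $(a_x,b_x)=(0,3\pi)$. Hence $\Lambda_{ES}=8$ and $\Lambda\le8+D(\pi,3\pi)=16$.

For every $x$ we have $\theta_x'=\sqrt2+\sin\theta_x>0$, and $\theta_x$ increases by $2\pi$ during the first full turn. So $b_x-a_x>2\pi$, and (2.3) gives $\Lambda=16$. All curves of the class that are $C^2$-close to $\gamma$ have $\mathcal E<16$.

Every curve of the class has $\mathcal E\ge D(0,3\pi)=8$. Equality would force $|\theta'|=|\sin\theta|$ with $\theta(0)=0$, and hence $\theta\equiv0$. So no curve of the class satisfies (1.6). ∎

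## 3. Estimates on a neck

This section concerns a single curve, with $V$ defined by the formula in (1.3). All constants $C$ are absolute.

An **$\varepsilon$-neck** is a compact arc $J$ with $\int_Jh^2d\sigma\le\varepsilon^2$ and a marked interior point, the *waist*, at which $\theta=\pi/2$. We put $\sigma=0$ at the waist and write
$$
\lambda=r(0),\qquad L=\log(1/\lambda),\qquad\|V\|^2=\int_JV^2d\mu.
$$
The norms $\|\cdot\|_p$ refer to $d\sigma$. Let $\theta_*\in(0,\pi)$ be the tangent angle of the catenary, so that
$$
\cos\theta_*=\tanh\sigma,\qquad\sin\theta_*=\operatorname{sech}\sigma,\qquad\theta_*'=-\sin\theta_*.
$$
Set $v=\theta-\theta_*$.

**Lemma 3.1 (shape).** *If $\varepsilon$ is smaller than an absolute constant, then on any $\varepsilon$-neck*
$$
\|v\|_\infty+\|v\|_2\le C\varepsilon,\qquad\frac\lambda2\le r\operatorname{sech}\sigma\le2\lambda,\qquad|z'-r\operatorname{sech}\sigma|\le r|v|. \tag{3.1}
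$$
*In particular, for every $\varrho>0$,*
$$
\{\varrho\le r\le2\varrho\}\text{ has $d\sigma$-measure at most }C. \tag{3.2}
$$

*Proof.* By (1.1), $v'+\beta v=h$ and $v(0)=0$, where $\beta=\int_0^1\cos(\theta_*+uv)\,du$ satisfies $|\beta-\tanh\sigma|\le|v|/2$. As long as $|v|\le1$, we have $\int_\tau^\sigma\beta\ge(\sigma-\tau)/2-\log2$ for $0\le\tau\le\sigma$. Hence
$$
|v(\sigma)|\le2\int_0^\sigma e^{-(\sigma-\tau)/2}|h(\tau)|\,d\tau\le2\varepsilon.
$$
By continuity this holds for all $\sigma\ge0$ in $J$. The case $\sigma\le0$ is symmetric. Young's convolution inequality gives the $L^2$ bound.

Next,
$$
\left|\Big(\log\frac{r}{\lambda\cosh\sigma}\Big)'\right|=|\cos\theta-\tanh\sigma|\le|v|\operatorname{sech}\sigma+\tfrac12v^2,
$$
and the right-hand side has integral $O(\varepsilon)$. This proves the bounds on $r$, and with them (3.2). The last bound in (3.1) follows from $z'=r\sin\theta$. ∎

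Define the *axial force*
$$
F=H'\cos\theta+\tfrac12H\kappa\sin\theta.
$$
From (1.1) we have $\kappa'=rH'-\kappa\cos\theta$ and $h+\kappa=2\theta'$. Differentiating $F$ and using these identities gives
$$
F'=\left(H''+\tfrac12\kappa^2H\right)\cos\theta=-r^2V\cos\theta. \tag{3.3}
$$

**Lemma 3.2 (a thin neck carries little force).** *Let $J$ be an $\varepsilon$-neck with $r\ge10$ at both ends. If $\varepsilon$ and $\lambda$ are smaller than an absolute constant, then*
$$
|F(0)|\le\frac CL\,(\varepsilon+\|V\|).
$$

*Proof.* Put $F_0=F(0)$ and $N=\varepsilon+\|V\|$. By (3.1), $J$ contains $[-L-1,L+1]$. On this interval $\int r\,d\sigma\le C$, and $r\ge1/4$ where $|\sigma|\ge L$. Since $\|rH\|_2\le\varepsilon$, there are points $\sigma_\pm$ with $\pm\sigma_\pm\in[L,L+1]$ and $|H(\sigma_\pm)|\le4\varepsilon$. By (3.3), (3.1) and the Cauchy–Schwarz inequality,
$$
|F(\sigma)-F_0|\le C\,r(\sigma)\|V\|. \tag{3.4}
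$$

*The two ends.* For $\pm\sigma\ge1$ we have $\pm\cos\theta\ge1/2$. There set
$$
m(\sigma)=\exp\int_{\pm1}^\sigma\tfrac12\kappa\tan\theta.
$$
Since $\kappa=h-2\sin\theta$, we have $\|\kappa\|_2+\|\sin\theta\|_2\le C$, and so $C^{-1}\le m\le C$. The definition of $F$ reads $(mH)'=mF/\cos\theta$. Integrating from $\pm1$ to $\sigma_\pm$ and using (3.4) gives
$$
H(\pm1)=-\ell_\pm F_0+O(N),\qquad\ell_\pm=\int_{\pm1}^{\sigma_\pm}\frac{m}{\cos\theta}\,d\sigma\in[L/C,\,CL]. \tag{3.5}
$$
Both $\ell_+$ and $\ell_-$ are positive: on the negative side, the direction of integration and the sign of $\cos\theta$ are both reversed.

*The core.* Put $M=\|H\|_{C^1[-1,1]}$ and $N_1=N+\varepsilon M$. By Lemma 3.1, in $L^1(-1,1)$,
$$
\tfrac12\kappa^2=2\operatorname{sech}^2\sigma+O(\varepsilon),\qquad\tfrac12\kappa\sin\theta=-\operatorname{sech}^2\sigma+O(\varepsilon).
$$
So (1.3) gives $\|H''+2\operatorname{sech}^2\sigma\,H\|_{L^1(-1,1)}\le CN_1$. The homogeneous equation has the solutions $1-\sigma\tanh\sigma$ and $\tanh\sigma$. Variation of constants yields
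$$
H=A_1(1-\sigma\tanh\sigma)+A_2\tanh\sigma+O(N_1)\quad\text{in }C^1[-1,1]. \tag{3.6}
$$
Consequently, in $L^1(-1,1)$,
$$
F=H'\tanh\sigma-H\operatorname{sech}^2\sigma+O(\varepsilon M)=-A_1+O(N_1).
$$
With (3.4) this gives $|A_1|\le|F_0|+CN_1$.

Evaluating (3.6) at $\sigma=1$ bounds $A_2$. With (3.5) we obtain
$$
M\le C(|A_1|+|H(1)|+N_1)\le C(L|F_0|+N+\varepsilon M).
$$
For small $\varepsilon$ it follows that $M\le C(L|F_0|+N)$.

Finally, add the two equations in (3.5). The odd term of (3.6) cancels in $H(1)+H(-1)$, so
$$
L|F_0|\le C(|A_1|+N_1)\le C(1+\varepsilon L)|F_0|+CN.
$$
For small $\varepsilon$ and large $L$, the first term on the right can be absorbed. ∎

From now on $\Delta=\partial_r^2+r^{-1}\partial_r$ is the flat Laplacian on radial functions on $\mathbb R^2$.

**Lemma 3.3 (linearization).** *In the situation of Lemma 3.2, assume also that $\lambda L\le\varepsilon$. Let $\psi$ be a smooth radial function on $\mathbb R^2$ such that $\psi(r)$ vanishes near both ends of $J$, and $|\nabla^k\psi|\le B(1+r)^{-2}$ for $0\le k\le3$. Then*
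$$
\left|\int_J\psi V\,d\mu-\int_Jr(\Delta\psi)_r\,dz\right|\le CB\left(\varepsilon+\frac1L\right)(\varepsilon+\|V\|).
$$

*Proof.* We may take $B=1$. Put
$$
\iota=\operatorname{sgn}\sigma,\qquad w=\operatorname{sech}\sigma+|v|+|h|,\qquad\omega=\frac{r}{1+r}\,w.
$$
Then $|\sin\theta|+|\kappa|+|\theta'|+|1-\iota\cos\theta|\le Cw$. Lemma 3.1 gives
$$
\|\omega\|_2^2\le C\lambda^2\int\frac{d\sigma}{(1+r)^2}+C\varepsilon^2\le C(\lambda^2L+\varepsilon^2)\le C\varepsilon^2.
$$
Since $\psi_r(0)=0$, we also have $|\psi_r|+r|\Delta\psi|\le Cr/(1+r)$. We now integrate by parts three times, separately on $\sigma>0$ and $\sigma<0$.

First, inserting the factor $\iota\cos\theta$ into $\int\psi V\,d\mu$ costs at most $C\|V\|\|\omega\|_2$. So by (3.3),
$$
\begin{aligned}
\int\psi V\,d\mu&=-\int\iota\psi F'\,d\sigma+O(\varepsilon\|V\|)\\
&=2\psi(\lambda)F(0)+\int\iota\,r\psi_r\cos\theta\,F\,d\sigma+O(\varepsilon\|V\|).
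\end{aligned}
$$

Second, insert the definition of $F$ and use $(r\psi_r)'=r^2\Delta\psi\cos\theta$. There is no boundary term at the waist, because $\cos\theta=0$ there. We get
$$
\begin{aligned}
\int\iota\,r\psi_r\cos\theta\,F\,d\sigma
&=-\int\iota\,rh\,\Delta\psi\cos^3\theta\,d\sigma+\int\iota\,\psi_r\,h\sin\theta\cos\theta\left(2\theta'+\tfrac12\kappa\right)d\sigma\\
&=-\int\iota\,rh\,\Delta\psi\cos\theta\,d\sigma+O(\|h\|_2\|\omega\|_2).
\end{aligned}
$$

Third, $rh\cos\theta=(r\sin\theta)'$ and $r\sin\theta\,d\sigma=dz$. Hence
$$
\begin{aligned}
-\int\iota\,rh\,\Delta\psi\cos\theta\,d\sigma&=2\lambda\,\Delta\psi(\lambda)+\int\iota\cos\theta\;r(\Delta\psi)_r\,dz\\
&=\int r(\Delta\psi)_r\,dz+O(\lambda+\|\omega\|_2^2).
\end{aligned}
$$

The total error is $O(|F(0)|+\lambda+\varepsilon\|V\|+\varepsilon^2)$. Lemma 3.2 and $\lambda\le\varepsilon/L$ finish the proof. ∎

## 4. A local criterion for finite-time blow-up

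Let $G_\tau$ be the biharmonic heat kernel on $\mathbb R^2$. It is the radial Schwartz function with Fourier transform $e^{-\tau|\xi|^4}$, so it has integral $1$ and $\partial_\tau G_\tau=-\Delta^2G_\tau$. Put
$$
\Psi_\tau(r)=\int_r^\infty G_\tau(\varrho)\,\varrho\,d\varrho.
$$
This function decays rapidly with all its derivatives, and
$$
\Psi_\tau(r)=\Psi_1(\tau^{-1/4}r),\qquad\Psi_1(0)=\frac1{2\pi},\qquad\partial_\tau\Psi_\tau=r(\Delta G_\tau)_r. \tag{4.1}
$$
Fix a smooth function $\chi:[0,\infty)\to[0,1]$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$.

**Theorem 4.** *For all $E_0,c_0>0$ there is $\varepsilon_0>0$ such that the following holds for $0<\varepsilon<\varepsilon_0$. Consider a flow of a sphere or torus of revolution, or of a cylinder of revolution with Dirichlet data whose boundary circles have radii greater than $2/\varepsilon$. Assume that at $t=0$:*

1. *$\int H^2d\mu\le E_0$;*
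2. *the profile contains an $\varepsilon$-neck $I$ with both ends on $\{r=1/\varepsilon\}$ and waist radius at most $\varepsilon^2$;*
3. *$\int_I\Psi_1(r)\,dz\le-c_0\varepsilon$.*

*Then $T\le1$.*

*Proof.* Suppose that the flow is smooth on $[0,1]$. Choose $\theta$ continuous in both variables.

In Steps 1 and 2 only, constants may depend on $E_0$, and we rescale space by $\varepsilon$ and time by $\varepsilon^4$. The ends of $I$ then lie on $\{r=1\}$, and the time interval is $[0,\varepsilon^4]$. The quantities $\int H^2d\mu$ and $\iint V^2d\mu\,dt$ are scale invariant, and both are at most $E_0$ by (1.4).

**Step 1: following the ends of the neck.** Consider a point of the profile with $r=1$, at any time. Within Euclidean arclength $1/2$ of it we have $1/2\le r\le3/2$, so the profile does not end there. On this piece $\int\theta_s^2\,ds\le C$, because $\theta_s=H-\sin\theta/r$. So there is $\ell=\ell(E_0)\in(0,1/10)$ such that $\theta$ changes by at most $1/10$ within arclength $4\ell$ of the point.

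Suppose in addition that $\theta$ is within $1/5$ of $\pi\mathbb Z$ at the point. Then the profile through it is a graph $z=u(r)$ over $U=[1-3\ell,1+3\ell]$. On this graph $\theta$ is within $3/10$ of $\pi\mathbb Z$, and $\|u_r\|_{H^1(U)}\le C$.

By Lemma 3.1, at $t=0$ we have $\theta=\pi+O(\varepsilon)$ at the first end of $I$ and $\theta=O(\varepsilon)$ at the last. By the implicit function theorem, each end continues as a smooth solution $\xi(t)$ of $r(\xi(t),t)=1$ for as long as its angle has changed by at most $1/10$. During that time the associated graph satisfies $u_t=V/\cos\theta$, and so
$$
\|u(t)-u(0)\|_{L^2(U)}\le C\sqrt t\le C\varepsilon^2.
$$
The interpolation inequality $\|f_r\|_{L^\infty}\le C\|f\|_{L^2}^{1/4}\|f\|_{H^2}^{3/4}$ shows that the angle has changed by at most $C\varepsilon^{1/2}$. For small $\varepsilon$, both ends therefore continue over the whole time interval.

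Let $I_t$ be the arc between them. Call the two graphs over $[1-3\ell,1]$ the *collars*. Since $\cos\theta$ has opposite signs on the two graphs, the ends never meet, and the collars are disjoint subarcs of $I_t$.

**Step 2: a local energy inequality.** Define a smooth cutoff $\eta:I_t\to[0,1]$ as follows. On the collars it is a fixed function of $r$, equal to $1$ for $r\le1-\ell$ and to $0$ for $r\ge1-\ell/2$. On the rest of $I_t$ it equals $1$. Put $\varphi=\eta^4$.

Let $\zeta$ be a second fixed smooth function of $r$ on the collars, with $0\le\zeta\le\eta$, $\zeta=\eta$ for $r\ge1-\ell$, and $\zeta=0$ for $r\le1-2\ell$. Extend it by zero.

From $\partial_tH=\Delta_gV+|A|^2V$ and $\partial_t\,d\mu=-HV\,d\mu$ we get
$$
\frac d{dt}\int_{I_t}\varphi H^2d\mu+2\int_{I_t}\varphi V^2d\mu=\int_{\rm collars}V\left(4\varphi_sH_s+2H\Delta_g\varphi-\varphi_rH^2\sin\theta\right)d\mu.
$$
On the collars $|A|\le C(1+|H|)$. Hence $|\varphi_r|\le C\eta^2\zeta$ and $|\Delta_g\varphi|\le C\eta^2(1+\zeta|H|)$ there. Put $Y=\int\varphi V^2d\mu$ and $P=\int\zeta^2H_s^2\,d\mu$. The right-hand side is then at most
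$$
\tfrac12Y+C\Big(1+P+\int\zeta^2H^4d\mu\Big).
$$
Integrating $(\zeta H^2)_s$ gives $\sup\zeta H^2\le C(1+\sqrt P)$, and therefore $\int\zeta^2H^4d\mu\le C(1+\sqrt P)$. Integration by parts and (1.3) give
$$
P=\int\zeta^2H(V+|A^0|^2H)\,d\mu-2\int\zeta\zeta_sHH_s\,d\mu\le C(1+\sqrt Y+\sqrt P).
$$
Thus $P\le C(1+\sqrt Y)$, and we conclude that
$$
\frac d{dt}\int_{I_t}\varphi H^2d\mu+Y\le C.
$$

Integrate this in time and return to the original scale. Let $J_t$ be $I_t$ with the parts of the collars where $r>(1-\ell)/\varepsilon$ removed. For small $\varepsilon$ and $0\le t\le1$,
$$
\int_{J_t}H^2d\mu+\int_0^t\!\!\int_{J_{t'}}V^2d\mu\,dt'\le\varepsilon^2+C\varepsilon^4\le4\varepsilon^2. \tag{4.2}
$$
At the two ends of $J_t$, the angle is within $3/10$ of $\pi$ and of $0$ respectively. So $\theta=\pi/2$ somewhere in between, and $J_t$ is a $2\varepsilon$-neck whose ends have radius at least $1/(2\varepsilon)$.

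Choose any waist of $J_t$, with radius $\lambda(t)$. No regularity of this choice in $t$ is needed. From here on, constants are absolute unless indicated. By (4.2), $\int_0^1\|V\|\,dt\le2\varepsilon$.

**Step 3: the neck stays thin.** If $\Phi(r)$ is smooth and vanishes near the ends of $J_t$, then integration by parts gives
$$
\frac d{dt}\int_{J_t}\Phi\,dz=\int_{J_t}\Phi_r\,(r_tz_s-z_tr_s)\,ds=-\int_{J_t}\frac{\Phi_r}{r}\,V\,d\mu. \tag{4.3}
$$
Let $Z(t)=\int_{J_t}\chi(r)\,dz$. By (4.3) and (3.2), $|\dot Z|\le C\|V\|$. By (3.1) and hypothesis 2, $Z(0)\le C\varepsilon$. So $Z\le C\varepsilon$ on $[0,1]$.

If $\lambda(t)\le1/4$, the set $\{r\le1\}$ has $d\sigma$-measure at least $L=\log(1/\lambda)$. Then (3.1) gives $Z\ge\frac12\lambda L-C\varepsilon$, and hence $\lambda L\le C\varepsilon$.

The function $r_{\min}(t)=\min_{J_t}r$ is continuous and satisfies $r_{\min}\le\lambda\le2r_{\min}$. We have just shown that $r_{\min}\le1/8$ implies $r_{\min}\le C\varepsilon$. Since $r_{\min}(0)\le\varepsilon^2$, it follows that for all $t\in[0,1]$
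$$
\lambda L\le C\varepsilon,\qquad L\ge\tfrac12|\log\varepsilon|. \tag{4.4}
$$
In particular, Lemma 3.3 applies to every $J_t$, with $C\varepsilon$ in place of $\varepsilon$.

**Step 4: an almost conserved quantity.** Let $\tau_0\in(0,1)$, to be chosen below. For $\tau\in[\tau_0,1]$ put
$$
\Phi_\tau(r)=\chi(8\varepsilon r)\Psi_\tau(r),\qquad\psi_\tau=-r^{-1}\partial_r\Phi_\tau.
$$
Then $\psi_\tau=G_\tau$ for $r\le1/(8\varepsilon)$, and $\psi_\tau$ satisfies the hypotheses of Lemma 3.3 with $B$ depending only on $\tau_0$.

By (4.1) and rapid decay, the function $\partial_\tau\Phi_\tau-r(\Delta\psi_\tau)_r$ is supported in $[1/(8\varepsilon),1/(4\varepsilon)]$ and bounded by $C(\tau_0)\varepsilon^3$. By (3.2), the corresponding part of $J_t$ has Euclidean length at most $C/\varepsilon$.

Set $Q(t)=\int_{J_t}\Phi_{1-t}\,dz$ for $0\le t\le1-\tau_0$. By (4.3), Lemma 3.3 and (4.4), with $\tau=1-t$,
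$$
|\dot Q|=\left|\int_{J_t}\psi_\tau V\,d\mu-\int_{J_t}\partial_\tau\Phi_\tau\,dz\right|\le C(\tau_0)\,\frac{\varepsilon+\|V\|}{|\log\varepsilon|}.
$$
Hypothesis 3 and rapid decay give $Q(0)\le-c_0\varepsilon+C\varepsilon^2$. Therefore
$$
Q(1-\tau_0)\le-c_0\varepsilon+C(\tau_0)\frac{\varepsilon}{|\log\varepsilon|}. \tag{4.5}
$$

**Step 5: the contradiction.** Put $\varrho=\tau_0^{1/4}$. By (4.1) there is an absolute $c>0$ such that $\Phi_{\tau_0}\ge0$ for $r\le c\varrho$. Using (3.1), and then summing over dyadic ranges of $r$ by (3.2), we obtain
$$
\begin{aligned}
Q(1-\tau_0)&\ge-2\lambda\int_{\{r\ge c\varrho\}}|\Psi_1(r/\varrho)|\,d\sigma-\|v\|_2\,\|r\,\Psi_1(r/\varrho)\|_2\\
&\ge-C\lambda-C\varepsilon\varrho.
\end{aligned}
$$
Together with (4.4) and (4.5), this gives
$$
c_0\le C\tau_0^{1/4}+\frac{C(\tau_0)}{|\log\varepsilon|}.
$$
This is false if we first choose $\tau_0$ small in terms of $c_0$, and then $\varepsilon_0$ small. ∎

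## 5. Singular initial data

### 5.1 Inserting a neck

Consider a profile of one of our three types that is smooth and regular except for one passage through a point $(0,x)$ of the axis. Assume that it arrives along a graph $z=x+u_-(r)$ and leaves along a graph $z=x+u_+(r)$, where $u_\pm$ are smooth even functions with $u_\pm(0)=0$.

**Lemma 5.1.** *For either choice of sign and all small $\varepsilon>0$, the parts of the two graphs with $r\le\varepsilon^2$ can be replaced by one arc $I$, contained in a ball of radius $O(\varepsilon^2)$ about $(0,x)$, so that:*

- *the new profile is smooth and regular;*
- *$\int_Ih^2d\sigma\le\varepsilon^2$, and the turning along $I$ is $\pm\pi+o(1)$;*
- *the flow starting from the new profile has $T\le\varepsilon^{12}$.*

*If $u_+>u_-$ for small $r>0$, the arc with turning $-\pi+o(1)$ is embedded.*

*Proof.* Reflection in the plane $z=x$ reverses turning, so it suffices to treat the turning $-\pi$. We may take $x=0$.

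The second derivatives of $e^{-|\xi|^4}$ vanish at $0$, so $\int_{\mathbb R^2}|y|^2G_1(y)\,dy=0$. Hence $G_1<0$ on some annulus. Fix a function $0\le\phi\in C_c^\infty((0,\infty))$ supported where $G_1<0$, with $\int(\Delta\phi)^2r\,dr=1/8$. Put
$$
c_0=-\int_0^\infty G_1\phi\,r\,dr>0.
$$

Let $\lambda=\varepsilon^3$, and dilate the profile by the factor $\varepsilon^{-3}$. Replace the two graphs by
$$
z=U_\pm(r)=\pm\lambda\chi(r)\operatorname{arcosh}(r/\lambda)\pm\varepsilon\phi(r)+(1-\chi(r))\,\varepsilon^{-3}u_\pm(\varepsilon^3r),\qquad r\ge\lambda.
$$
Fix $r_0\in(0,1)$ below the support of $\phi$. For $r\le r_0$ the two new graphs together form the catenary $r=\lambda\cosh(z/\lambda)$. Beyond a fixed radius they agree with the old graphs. So the new profile is smooth and regular.

Let $I$ be the part of the new graphs with $r\le1/\varepsilon$. Along $I$ the angle goes from $\pi+o(1)$ to $o(1)$, and it equals $\pi/2$ at $r=\lambda$. If $u_+>u_-$, then $U_+>U_-$ for $r>\lambda$, so $I$ is embedded.

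We have $H=0$ for $r\le r_0$. On $[r_0,1/\varepsilon]$, the functions $f=U_\pm\mp\varepsilon\phi$ satisfy
$$
|f_{rr}|+|f_r|/r=O(\varepsilon^3|\log\varepsilon|).
$$
Hence $H=\varepsilon\Delta\phi+O(\varepsilon^3|\log\varepsilon|)$ on both graphs. Since $\mu(I)=O(\varepsilon^{-2})$,
$$
\Big(\int_IH^2d\mu\Big)^{1/2}=\frac\varepsilon2+o(\varepsilon).
$$
Also, since $\partial_r\Psi_1=-rG_1$,
$$
\int_I\Psi_1\,dz=\int_\lambda^{1/\varepsilon}\Psi_1\,(U_+-U_-)_r\,dr=2\varepsilon\int\Psi_1\phi_r\,dr+o(\varepsilon)=-2c_0\varepsilon+o(\varepsilon).
$$
The total energy is bounded independently of $\varepsilon$, and any boundary circles have radius of order $\varepsilon^{-3}$. So Theorem 4 gives $T\le1$ for small $\varepsilon$. Undoing the dilation gives $T\le\varepsilon^{12}$. ∎

### 5.2 Proof of Theorem 1(b)

We first show that (2.2) is almost attained. Let $\alpha,\beta\in\mathbb R$, at least one of them in $\pi\mathbb Z$. We claim that there is a smooth function $\vartheta$ on a compact interval, going from $\alpha$ to $\beta$, such that
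$$
\vartheta'=\sin\vartheta\ \text{ near both ends},\qquad\int(\vartheta'-\sin\vartheta)^2d\sigma<D(\alpha,\beta)+\delta/4. \tag{5.1}
$$
If $\alpha=\beta$, take a constant. Otherwise solve $\vartheta'=\operatorname{sgn}(\beta-\alpha)\sqrt{\sin^2\vartheta+\nu^2}$ with $\nu>0$. The integral in (5.1) is then at most
$$
2\left|\int_\alpha^\beta\sqrt{\sin^2u+\nu^2}\,du\right|+2(\cos\beta-\cos\alpha),
$$
which tends to $D(\alpha,\beta)$ as $\nu\to0$. Near each end, use a cutoff to interpolate to the solution of $\vartheta'=\sin\vartheta$ with the same end value. This change is arbitrarily small in $H^1$, which proves the claim.

Now fix any $\gamma\in\mathcal C$, with angle function $\theta$. Choose $x\in\mathbb R$, $p\in2\pi\mathbb Z$ and $q=p\pm\pi$ such that
$$
8+D(a_x,p)+D(q,b_x)<\Lambda(\mathcal C)+\delta/4.
$$

Take $\vartheta$ as in (5.1) from $a_x$ to $p$, and extend it forwards by the constant $p$. Solve $r'=r\cos\vartheta$, $z'=r\sin\vartheta$ starting at $M_x(\gamma(0))$, and apply $M_x^{-1}$. The resulting curve $\gamma^-$ starts with the prescribed data and ends along a geodesic running into $(0,x)$. Its energy is less than $D(a_x,p)+\delta/4$.

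Likewise take $\vartheta$ from $q$ to $b_x$, extend it backwards by the constant $q$, integrate backwards from $M_x(\gamma(1))$, and apply $M_x^{-1}$. The resulting curve $\gamma^+$ leaves $(0,x)$ along a geodesic and ends with the prescribed data. Its energy is less than $D(q,b_x)+\delta/4$.

The geodesics ending at $(0,x)$ are the ray $z=x$ and semicircles centred on the axis. So $\gamma^-$ followed by $\gamma^+$ is a profile as in Lemma 5.1.

By (1.5), the tangent angle runs from $\theta(0)$ to $p-\pi$ along $\gamma^-$, and from $q-\pi$ to $\theta(1)$ along $\gamma^+$. Insert the arc $I$ of Lemma 5.1 with turning $q-p+o(1)$. The total turning of the resulting curve $\gamma_0$ differs from $[\theta]$ by a multiple of $2\pi$ that is $o(1)$. Hence $\gamma_0\in\mathcal C$.

By (1.2), $\mathcal E(I)\le8+\varepsilon^2$. Therefore
$$
\mathcal E(\gamma_0)<\Lambda(\mathcal C)+\tfrac34\delta+\varepsilon^2.
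$$
Near each boundary circle the surface is part of a sphere or a plane. It is stationary there, so the compatibility conditions of all orders hold. Its flow has $T\le\varepsilon^{12}$. Taking $\varepsilon$ small completes the proof. ∎

### 5.3 Proof of Theorem 3

For the sphere, take two unit spheres that touch externally at a point of the axis. Their total Willmore energy is $8\pi$. Traverse the lower one first, so that $u_+>u_-$. Lemma 5.1 gives an embedded sphere with $\mathcal W\le8\pi+\frac\pi2\varepsilon^2$ and $T\le\varepsilon^{12}$.

For the torus, take the unit sphere and the ellipsoid $r^2/(1-\nu)^2+z^2=1$. They touch only at the two poles. For small $\nu>0$ their total Willmore energy is less than $8\pi+\delta/2$. Traverse the ellipsoid upwards and the sphere downwards, so that $u_+>u_-$ at both poles.

Carry out the construction of Lemma 5.1 at both poles. For small $\varepsilon$ this gives an embedded torus with $\mathcal W<8\pi+\delta$. Outside one neck, Theorem 4 requires only a bound on the total energy, so again $T\le\varepsilon^{12}$. ∎

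## References

[B] S. Blatt, *A singular example for the Willmore flow*, Analysis 29 (2009).

[BS] S. Blatt, M. Schlierf, *A new localization approach for Willmore flows: Asymptotic analysis for the Dirichlet problem*, arXiv:2610.26602.

[BG] R. Bryant, P. Griffiths, *Reduction for constrained variational problems and $\int\frac12k^2\,ds$*, Amer. J. Math. 108 (1986).

[DMSS] A. Dall'Acqua, M. Müller, R. Schätzle, A. Spener, *The Willmore flow of tori of revolution*, Anal. PDE 17 (2024), 3079–3124.

[E] S. Eichmann, *Improved long time existence for the Willmore flow of surfaces of revolution with Dirichlet data*, arXiv:2402.05580.

[EG] S. Eichmann, H.-C. Grunau, *Existence for Willmore surfaces of revolution satisfying non-symmetric Dirichlet boundary conditions*, Adv. Calc. Var. 12 (2019).

[KS1] E. Kuwert, R. Schätzle, *Gradient flow for the Willmore functional*, Comm. Anal. Geom. 10 (2002).

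[KS2] E. Kuwert, R. Schätzle, *Removability of point singularities of Willmore surfaces*, Ann. of Math. 160 (2004).

[MBS] E. Mäder-Baumdicker, J. Seidel, *The Willmore energy landscape of spheres and avoidable singularities of the Willmore flow*, arXiv:2506.23359.

[MS1] U. F. Mayer, G. Simonett, *A numerical scheme for axisymmetric solutions of curvature-driven free boundary problems, with applications to the Willmore flow*, Interfaces Free Bound. 4 (2002), 89–109.

[MS2] U. F. Mayer, G. Simonett, *Self-intersections for the Willmore flow*, in: Evolution Equations: Applications to Physics, Industry, Life Sciences and Economics, Birkhäuser, 2003.

[R] T. Rivière, *Analysis aspects of Willmore surfaces*, Invent. Math. 174 (2008).

[S1] M. Schlierf, *On the convergence of the Willmore flow with Dirichlet boundary conditions*, arXiv:2303.05374.

[S2] M. Schlierf, *Global existence for the Willmore flow with boundary via Simon's Li–Yau inequality*, arXiv:2402.07755.
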